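\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Nonlinear Functions on the Classical Matrix Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\begin{center}{\sc Abstract}\end{center}
{\small Let $U,V$ be independent Haar-distributed elements of $SO(n)$ or $SU(n)$, and let $D_1,\dots,D_k$ be fixed. If linear functions of the matrices $UD_iV$ are nearly uncorrelated, then arbitrary functions of them are nearly independent, with estimates that reach events of probability $e^{-cn}$. More precisely, these matrices satisfy forward and reverse H\"older inequalities with the exponents of equicorrelated Gaussian vectors, and linear functions show that the exponents are best possible. It follows that the progressions $X,XY,\dots,XY^{k-1}$ mix for every length $k$. The proofs rest on an abstract theorem by which, under continuous symmetries on both sides, pairwise mixing implies mixing of all orders.}
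\end{quote}

\section{Introduction}

Let $G$ be $SO(n)$ or $SU(n)$, with Haar probability measure $\mu$. Sharpening a limit theorem of D'Aristotile, Diaconis and Newman \cite{DDN}, Meckes \cite{M1} showed that every normalized real linear function of a Haar orthogonal or unitary matrix is within $O(1/n)$ of Gaussian in total variation. By the multivariate version \cite{CM}, uncorrelated linear functions are asymptotically independent. For jointly Gaussian matrices far more is true: once their linear functions are uncorrelated, \emph{all} functions of them are independent. This paper proves a counterpart for Haar measure.

Let $U,V$ be independent and Haar-distributed, fix $D_1,\dots,D_k\in G$, and put $X_i=UD_iV$. Each $X_i$ is Haar-distributed, and $\E[X_j|X_i]=\frac1n\tr(D_i^{-1}D_j)X_i$. Linear functions of different $X_i$ therefore have correlation at most
$$\epsilon=\max_{i\ne j}\frac{|\tr(D_i^{-1}D_j)|}{n}.$$
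However large $k$ is, the joint law of the $X_i$ lives on a set of dimension at most $2\dim G$. Nevertheless, Theorems \ref{orth} and \ref{unit} below show that for $L\ge1$ and all measurable $f_1,\dots,f_k:G\to[e^{-L},1]$,
\begin{equation}\label{holder}
\prod_{i=1}^k\|f_i\|_{1-r}\;\le\;\E\prod_{i=1}^kf_i(X_i)\;\le\;\prod_{i=1}^k\|f_i\|_{1+r},
\end{equation}
provided that $Ck(\epsilon+\sqrt{kL/n})\le r<1$. Moreover, \eqref{holder} holds for any fixed $r$ with $(k-1)\epsilon<r<1$ once $L/n$ is small enough. The value $(k-1)\epsilon$ is the threshold for equicorrelated Gaussian vectors, and it cannot be lowered.

The main application is to progressions. Let $X,Y$ be independent and Haar-distributed, and let $A_1,\dots,A_k\subseteq G$ be measurable. Put $\alpha=\prod\mu(A_i)$ and $L=\log(n/\alpha)$. By Theorem \ref{words}, if $L\le c_kn$ then
\begin{equation}\label{AP}
\P\big(X\in A_1,\,XY\in A_2,\,\dots,\,XY^{k-1}\in A_k\big)=\alpha\exp\Big(O_k\big(L^{3/2}/\sqrt n\big)\Big).
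\end{equation}
The range $L\le c_kn$ is optimal up to the constant. The powers of $Y$ may be replaced by any distinct words in independent Haar matrices.

Comparisons between Haar and Gaussian matrices have mostly concerned a limited number of linear functions, such as the entries of a small block; see \cite{JM,M2}. In Gaussian space, the case $k=2$ of \eqref{holder} is Nelson's hypercontractive inequality \cite{Nel} together with Borell's reverse inequality \cite{Bor}. The case of general $k$ is covered by Chen, Dafnis and Paouris \cite{CDP}. On the sphere, Klartag and Regev \cite{KR} used hypercontractivity to prove a mixing theorem for sets of measure at least $\exp(-cn^{1/3})$. The closest earlier work is that of Ellis, Kindler, Lifshitz and Minzer \cite{EKLM}, who proved mixing of the triple $(X,Y,XY)$ in compact Lie groups in that same range. Our theorems also cover this triple. They give the estimate \eqref{AP} for it throughout $L\le cn$, with an error term of the optimal order.

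A second motivation comes from quasirandom groups, those with no nontrivial representation of small dimension. Gowers \cite{Gow} proved that $(X,Y,XY)$ mixes in such groups and raised the question for three-term progressions. For finite groups this was settled by Tao \cite{Tao} for $SL_d(\mathbb F_q)$, by Peluse \cite{Pel} for nonabelian simple groups, and by Bhangale, Harsha and Roy \cite{BHR} in general. Tao also considered longer progressions, and obtained a partial result for length four in $SL_2$, with the common difference restricted. To our knowledge, mixing of unrestricted progressions of length $k\ge4$ was not known in any family of groups, even for sets of constant measure.

The method is to replace each $f_i$ in turn by the best competitor of the same norm. The gradient of the new function can be computed in two ways, by translating on the left or on the right. The two answers differ by the adjoint action of a Haar matrix, which makes them nearly orthogonal. Since they must agree, the gradient is small, and the iteration converges to constants. Writing a logarithmic gradient as a conditional expectation goes back to the Stam--Blachman inequality \cite{Bla}. The use of the degree decomposition together with the heat semigroup follows \cite{EKLM}.

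The argument needs a connected group, and says nothing about finite groups. It also sees only the largest correlation $\epsilon$. We do not know whether \eqref{holder} holds under the full Gaussian condition of \cite{CDP}, which involves the eigenvalues of the correlation matrix.

\medskip

{\bf Notation and Conventions.}
The letters $C,c$ denote positive constants that may change from line to line. They are absolute unless a dependence is indicated. Throughout, $k\ge2$ and $n\ge5$. For $p>0$, $\|f\|_p=(\int|f|^pd\mu)^{1/p}$, and likewise for random variables.

The Lie algebra $\g$ carries an $\Ad$-invariant inner product. For matrices this is $\langle u,v\rangle=\Re\tr(uv^*)$, and $|u|$ is the Hilbert--Schmidt norm. The two gradients of $f$ are defined by
$$\langle\nabla^{\rm left}f(x),u\rangle=\tfrac{d}{dt}f(e^{tu}x)\big|_{t=0},\qquad
\langle\nabla^{\rm right}f(x),u\rangle=\tfrac{d}{dt}f(xe^{tu})\big|_{t=0}.$$
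They satisfy $\nabla^{\rm left}f(x)=\Ad_x\nabla^{\rm right}f(x)$, and $|\nabla f|$ denotes their common length.

If the law of $S$ is conjugation-invariant and $\rho$ is an irreducible complex representation, then $\E\rho(S)$ is a scalar, denoted $\widehat S(\rho)$. The operator $\phi\mapsto\E\phi(\,\cdot\,S)$ multiplies the matrix coefficients of $\rho$ by $\widehat S(\rho)$.

\section{An abstract independence theorem}

In this section $G$ is any compact connected Lie group. A \emph{network} is a family of random elements
$$X_i=U_{a_i}D_iU_{b_i}^{-1},\qquad 1\le i\le k.$$
Here $a_i<b_i$ are positive integers, called vertices, and $U_1,U_2,\dots$ are independent and Haar-distributed. The tuple $(D_1,\dots,D_k)$ is fixed, or random and independent of the $U_a$. Indices $i,j$ are \emph{parallel} if $(a_i,b_i)=(a_j,b_j)$. In the family $UD_iV$ all indices are parallel. The triple $(X,Y,XY)$ is the network $(U_1U_2^{-1},U_2U_3^{-1},U_1U_3^{-1})$, in which none are.

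For $i\neq j$ let $S_{ij}=X_i^{-1}X_j$. If $i,j$ are parallel, then $S_{ij}=U_{b_i}D_i^{-1}D_jU_{b_i}^{-1}$. Otherwise $X_i$ and $X_j$ are independent, and $S_{ij}$ is Haar-distributed. In both cases $S_{ij}$ is independent of $X_i$ and has a conjugation-invariant law.

\begin{thm}\label{abs}
Let $X_1,\dots,X_k$ be a network, let $m\ge1$ be an integer, and let $q\ge1$ and $\gamma>0$. Suppose that
\begin{equation}\label{hyp}
\big\|\langle u(XS),\Ad_Xv(XS')\rangle\big\|_q\le\gamma\,\|u\|_{2q}\|v\|_{2q}
\end{equation}
for all bounded measurable $u,v:G\to\g$. This is required whenever $X,S,S'$ are independent, $X$ is Haar-distributed, and each of $S,S'$ is a product of $m$ independent factors, each distributed as one of the $S_{ij}$.

If $L>0$ and
$$(k-1)\,\gamma^{1/(2m)}e^{kL/q}<r<1,$$
then \eqref{holder} holds for all measurable $f_i:G\to[e^{-L},1]$.
\end{thm}

{\bf Remark:} The hypothesis involves only the laws of pairs $(X_i,X_j)$, while the conclusion concerns all $k$ variables. Note also that if \eqref{holder} holds for $L=1$ and some $r\le\frac12$, then
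\begin{equation}\label{additive}
\Big|\E\prod f_i(X_i)-\prod\int f_i\,d\mu\Big|\le C_kr\qquad\text{for all }f_i:G\to[-1,1].
\end{equation}
Indeed, functions with values in $[\frac12,1]$ satisfy $|\|f\|_{1\pm r}-\|f\|_1|\le Cr$. The general case follows by multilinearity, writing $f=4(\frac{3+f}4-\frac34)$.

\begin{proof}[Proof of Theorem \ref{abs}]
Each $X_i$ is Haar-distributed, so by approximation in $L^1$ we may assume that the $f_i$ are Lipschitz. Let $p=1+r$ or $p=1-r$, and write $\Lambda=\E\prod f_i(X_i)$.

\emph{Step 1: two formulas for a gradient.}
Fix $i$. For $x\in G$, let $(X_j^x)_j$ be the family obtained by setting $U_{a_i}=xU_{b_i}D_i^{-1}$. By invariance of Haar measure, setting $U_{b_i}=x^{-1}U_{a_i}D_i$ instead gives the same law. This is the conditional law of the network given $X_i=x$, and $X_j^x$ is distributed as $xS_{ij}$ for $j\ne i$. Put
$$F_i(x)=\E\prod_{j\ne i}f_j(X_j^x),\qquad\text{so that}\qquad\Lambda=\int f_iF_i\,d\mu.$$

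Replacing $U_a$ by $gU_a$ sends $X_j$ to $gX_j$ if $a=a_j$, sends it to $X_jg^{-1}$ if $a=b_j$, and fixes it otherwise. For a function attached to the index $j$, let $\nabla^a$ accordingly mean $\nabla^{\rm left}$, $-\nabla^{\rm right}$ or $0$.

In the first description of $X^x_j$, replacing $x$ by $gx$ replaces $U_{a_i}$ by $gU_{a_i}$. In the second, replacing $x$ by $xg^{-1}$ replaces $U_{b_i}$ by $gU_{b_i}$. Hence $F_i$ is Lipschitz, and for both $a=a_i$ and $a=b_i$,
\begin{equation}\label{score}
\nabla^a\log F_i(x)=\sum_{j\ne i}\E\big[w_x\,\nabla^a\log f_j(X^x_j)\big],\qquad
w_x=\frac{\prod_{l\ne i}f_l(X_l^x)}{F_i(x)}.
\end{equation}
This holds for almost every $x$, by dominated convergence. Indeed, Rademacher's and Fubini's theorems show that for almost every $x$, the point $X_j^x$ is almost surely a point of differentiability of $f_j$. Note that $\E w_x=1$ and $0\le w_x\le e^{kL}$.

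\emph{Step 2: improving one function.}
For $\tau>0$, let $\tilde f_i(x)$ be the point of $[e^{-L},1]$ nearest to $(\tau F_i(x))^{1/(p-1)}$. Since $e^{-kL}\le F_i\le1$, the intermediate value theorem gives a $\tau$ with $\|\tilde f_i\|_p=\|f_i\|_p$.

On $[e^{-L},1]$, the function $y\mapsto\tau F_i(x)y-y^p/p$ attains at $y=\tilde f_i(x)$ its maximum if $p>1$, and its minimum if $p<1$. Integrating over $x$ shows that replacing $f_i$ by $\tilde f_i$ does not decrease $\Lambda$ if $p>1$, and does not increase it if $p<1$. Moreover $\tilde f_i$ is Lipschitz, and almost everywhere
\begin{equation}\label{clip}
\nabla^a\log\tilde f_i=\frac{\kappa}{p-1}\nabla^a\log F_i,\qquad\kappa=\kappa(x)\in\{0,1\}.
\end{equation}

\emph{Step 3: contraction.}
Make this replacement for $i=1,\dots,k,1,\dots,k,\dots$ in turn. Let $\phi_t$ be the function produced at time $t$, and let $i(t)$ be its index. For $t\ge k$, the other current functions are $\phi_{t-1},\dots,\phi_{t-k+1}$. By \eqref{score} and \eqref{clip}, for either vertex $a$ of $i(t)$,
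$$\nabla^a\log\phi_t(x)=\frac1{p-1}\sum_s\int\nabla^a\log\phi_s(y)\,Q_{t,s}(x,dy).$$
The sum is over those $s\in[t-k+1,t-1]$ for which $a$ is a vertex of $i(s)$. Each $Q_{t,s}(x,\cdot)$ is a positive measure of mass at most $1$, dominated by $e^{kL}$ times the law of $xS_{i(t)i(s)}$.

For $t>mk$, apply this formula $m$ times, keeping $a$ fixed. Null sets cause no difficulty, since $XS$ is Haar-distributed whenever $X$ is. This writes $(p-1)^m\nabla^a\log\phi_t(x)$ as a sum of at most $(k-1)^m$ terms $\int u(y)Q(x,dy)$. In each term:
\begin{itemize}
\item $u=\nabla^a\log\phi_s$ for some $s\in[t-mk,t)$;
\item $Q(x,\cdot)$ has mass at most $1$, and is dominated by $e^{kmL}$ times the law of $xS$, with $S$ as in the statement.
\end{itemize}

Use this expansion at both vertices $a=a_{i(t)}$ and $b=b_{i(t)}$ in the identity
$$|\nabla\log\phi_t(x)|^2=-\big\langle\nabla^a\log\phi_t(x),\Ad_x\nabla^b\log\phi_t(x)\big\rangle.$$
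It bounds $r^{2m}|\nabla\log\phi_t(x)|^2$ by a sum of at most $(k-1)^{2m}$ terms. By H\"older's inequality, each satisfies
\begin{multline*}
\iint|\langle u(y),\Ad_xv(z)\rangle|\,Q(x,dy)\,Q'(x,dz)\\
\le\Big(e^{2kmL}\,\E|\langle u(xS),\Ad_xv(xS')\rangle|^q\Big)^{1/q}.
\end{multline*}
Now take $L^q(\mu)$ norms in $x$ and apply \eqref{hyp}. The finite numbers $N_t=\|\nabla\log\phi_t\|_{2q}$ satisfy
$$N_t^2\le\Big(\frac{k-1}{r}\Big)^{2m}e^{2kmL/q}\,\gamma\max_{t-mk\le s<t}N_s^2.$$
The factor in front of the maximum is less than $1$, so $N_t\to0$.

\emph{Step 4: the limit.}
Since $G$ is connected, the Poincar\'e inequality gives $\|\phi_t-\int\phi_t\,d\mu\|_2\to0$. The $p$-norms never change, so the function with index $i$ converges in $L^2$ to the constant $\|f_i\|_p$. Therefore $\Lambda$ converges to $\prod\|f_i\|_p$. The monotonicity in Step 2 gives both inequalities in \eqref{holder}.
\end{proof}

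The case $q=2$ already shows that pairwise mixing implies mixing of every order.

\begin{cor}\label{general}
Let $G$ be semisimple, with every simple ideal of $\g$ of dimension at least $d_0$. Suppose that a network satisfies $|\widehat{S_{ij}}(\rho)|\le\beta$ for all $i\ne j$ and all nontrivial irreducible $\rho$. Then for all measurable $f_i:G\to[-1,1]$,
$$\Big|\E\prod f_i(X_i)-\prod\int f_i\,d\mu\Big|\le C_k\big(\beta+d_0^{-1}\big)^{1/4}.$$
\end{cor}

\begin{proof}
Take $m=1$ and $q=2$. Put $\bu=u\otimes u$ and $\bv=v\otimes v$. The square of the left side of \eqref{hyp} is
$$\int\big\langle\E\bu(xS),\Ad_x^{\otimes2}\E\bv(xS')\big\rangle\,d\mu(x).$$
Replacing the two expectations by $\int\bu\,d\mu$ and $\int\bv\,d\mu$ changes this by at most $2\beta\|u\|_4^2\|v\|_4^2$. What remains is $\E\langle u(Y),\Ad_Xv(Z)\rangle^2$, with $X,Y,Z$ independent and Haar-distributed. By Schur orthogonality on the simple ideals, it is at most $\|u\|_2^2\|v\|_2^2/d_0$.

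Thus \eqref{hyp} holds with $\gamma^2=2\beta+1/d_0$. Apply Theorem \ref{abs} with $L=1$, and then \eqref{additive}. If the required $r$ exceeds $\frac12$, the claim is trivial.
\end{proof}

\section{The Orthogonal Group}

The goal of this section is the following result.

\begin{thm}\label{orth}
Let $X_1,\dots,X_k$ be a network in $SO(n)$ with fixed $D_i$. Suppose that $|\tr(D_i^{-1}D_j)|\le\epsilon n$ whenever $i\ne j$ are parallel. Let $L\ge1$ and $0<r<1$. Then \eqref{holder} holds for all measurable $f_i:SO(n)\to[e^{-L},1]$ in each of the following cases:
\begin{enumerate}
\item[(a)] $r\ge Ck\big(\epsilon+\sqrt{kL/n}\big)$;
\item[(b)] $r>(k-1)\epsilon$ and $L\le c(k,\epsilon,r)\,n$.
\end{enumerate}
\end{thm}

Linear functions show that the threshold in (b) is exact. Let all indices be parallel, put $R_{ij}=\tr(D_i^{-1}D_j)/n$, and take $f_i(x)=\frac12(1+\theta x_{11})$. As $\theta\to0$,
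\begin{align*}
2^k\,\E\prod f_i(X_i)&=1+\frac{\theta^2}n\sum_{i<j}R_{ij}+O(\theta^3),\\
2^k\prod\|f_i\|_{1\pm r}&=1\pm\frac{kr\theta^2}{2n}+O(\theta^3).
\end{align*}
If all $R_{ij}=\epsilon$, the upper bound in \eqref{holder} forces $r\ge(k-1)\epsilon$. If all $R_{ij}=-\epsilon$, the lower bound does.

The proof uses concentration of measure in the following form \cite[Theorem 5.17]{M2}. Let $G$ be $SO(n)$ or $SU(n)$. If a real function $F$ on $G^\ell$ is $K$-Lipschitz for the $\ell^2$-sum of the Hilbert--Schmidt metrics, then
\begin{equation}\label{conc}
\P(|F-\E F|\ge t)\le2e^{-cnt^2/K^2}.
\end{equation}
In particular, $\|F-\E F\|_p\le CK\sqrt{p/n}$ for $p\ge1$.

Let $\H_d\subset L^2(G)$ consist of the polynomials of degree at most $d$ in the matrix entries that are orthogonal to all polynomials of lower degree. These spaces are invariant under both translations, and $L^2(G)=\bigoplus_d\H_d$. The matrix coefficients of an irreducible $\rho$ therefore lie in a single $\H_d$, and we write $\deg\rho=d$.

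The first lemma bounds normalized characters in terms of the trace alone. Character estimates of a related kind appear in \cite{AGL}.

\begin{lemma}\label{char}
There is an absolute constant $C_0\ge1$ with the following property. Let $s\in G$ satisfy $|\tr s|\le\epsilon n$, and let $S=UsU^{-1}$ with $U$ Haar-distributed. For every integer $N\ge1$ and every irreducible $\rho$,
$$|\widehat S(\rho)|\le\eta^{\min(\deg\rho,N)},\qquad\text{where }\eta=\epsilon+C_0\sqrt{N/n}.$$
\end{lemma}

\begin{proof}
We may assume that $\eta<1$ and that $\rho$ is nontrivial. Every highest weight of $SO(n)$ is a sum of weights of decomposable highest weight vectors in the spaces $\bigwedge^j\C^n$, $1\le j\le n/2$. Indeed, let $z_1,z_2,\dots$ be the usual isotropic weight vectors. Then the vectors $z_1\wedge\dots\wedge z_j$ suffice, together with $z_1\wedge\dots\wedge z_{n/2-1}\wedge\bar z_{n/2}$ for even $n$.

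A tensor product of such vectors generates $\rho$. Hence $\rho$ has a unit vector $v$ with
\begin{equation}\label{minors}
|\langle\rho(x)v,v\rangle|=\prod_l|\det x_{E_l}|,\qquad j_l:=\dim E_l\le\frac n2,\qquad\sum_lj_l\ge\deg\rho,
\end{equation}
where $x_E$ is the compression of $x$ to a subspace $E\subset\C^n$. For $\dim E=j$, put $Z_E=|S_E|/\sqrt j$. Then $Z_E\le1$, and $|\det S_E|\le Z_E^j$ by the arithmetic-geometric mean inequality. So
\begin{equation}\label{amgm}
|\widehat S(\rho)|=|\E\langle\rho(S)v,v\rangle|\le\E\prod_lZ_{E_l}^{j_l}.
\end{equation}

Let $P$ be the orthogonal projection onto $E$, so that $jZ_E^2=\tr(PSPS^{-1})$. The map $A\mapsto\E SAS^{-1}$ fixes $I$. On skew matrices and on traceless symmetric matrices it acts by the respective scalars
\begin{equation}\label{scalars}
\frac{(\tr s)^2-\tr s^2}{n(n-1)}\qquad\text{and}\qquad\frac{(\tr s)^2+\tr s^2-2}{(n-1)(n+2)}.
\end{equation}
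Both are at most $\epsilon^2+3/n$. Since $|P-\frac jnI|^2=j-j^2/n$, we obtain
$$\E Z_E^2\le\epsilon^2+(1-\epsilon^2)\frac jn+\frac3n.$$
Also, $Z_E$ is a $2/\sqrt j$-Lipschitz function of $U$. By \eqref{conc}, there is an absolute constant $C_1$ such that
\begin{equation}\label{Z}
\|Z_E\|_p\le\Big(\epsilon^2+(1-\epsilon^2)\frac jn\Big)^{1/2}+C_1\sqrt{\frac p{jn}}\qquad(p\ge j).
\end{equation}
Take $C_0=10+8C_1$.

Suppose first that all $j_l\le N$. Then \eqref{Z} gives $\|Z_{E_l}\|_N\le\eta$. Lower the exponents in \eqref{amgm} until their sum is $\min(\deg\rho,N)$. H\"older's inequality then gives the claim.

Otherwise some $E=E_l$ has dimension $j=tN$ with $t>1$. Put $y=\|Z_E\|_j$. Then \eqref{amgm} is at most $y^{tN}$, so it suffices to show that $y^t\le\eta$. By \eqref{Z},
$$y\le\epsilon+\sqrt{tN/n}+C_1/\sqrt n.$$
If $t\le100$, this is at most $\eta$, and we are done. If $t>100$, it is at most $\sqrt t\,\eta$. Since $j\le n/2$ and $C_1/\sqrt n\le(1-\epsilon)/8$, inequality \eqref{Z} also gives
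$$y\le1-\frac{1-\epsilon}4+\frac{1-\epsilon}8\le e^{-(1-\eta)/8}.$$
For $\eta\ge\frac12$ it follows that $y^t\le e^{-2(1-\eta)}\le\eta$. For $\eta<\frac12$ it follows that $y^t\le\sqrt t\,\eta\,e^{-(t-1)/16}\le\eta$.
\end{proof}

Let $q\ge2$ be an even integer, and let $\pi=\Ad^{\otimes q}$ act on the complexification of $\g^{\otimes q}$. This space is the orthogonal sum of invariant subspaces $\mathcal E_d$, $0\le d\le2q$, where $\mathcal E_d$ collects the irreducible constituents of degree $d$. A subscript $d$ will denote the projection onto $\mathcal E_d$.

The next lemma says that a pure tensor has little weight in low degrees. Its proof is a dynamic form of the linear and quadratic conditions used in \cite{M1}.

\begin{lemma}\label{profile}
If $\sqrt{q/n}\le\eta\le1$ and $u\in\g$, then
$$\sum_d\eta^d\,|(u^{\otimes q})_d|^2\le(C\eta^2)^q|u|^{2q}.$$
\end{lemma}

\begin{proof}
Assume that $|u|=1$. Let $(e_\nu)$ be an orthonormal basis of $\g$, and let $\Delta=\sum e_\nu^2$ be the Laplacian. It acts on the matrix coefficients of $\rho$ by a scalar $-\lambda_\rho$. As matrices,
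$$\sum e_\nu^2=-\lambda I,\quad\lambda=\frac{n-1}2,\qquad\sum e_\nu\otimes e_\nu=\tfrac12(K-\Sigma).$$
Here $\Sigma$ is the flip, and $K=\sum_{a,b}E_{ab}\otimes E_{ab}$ is positive semidefinite. Applying these identities on $(\C^n)^{\otimes d}$ and on $\bigwedge^2\C^n$ gives
\begin{equation}\label{casimir}
\lambda_\rho\le d\lambda+d^2\quad\text{if }\deg\rho=d,\qquad\lambda':=\lambda_{\Ad}\ge2\lambda-1.
\end{equation}

Let $B_s$ be the Brownian motion with generator $\Delta$ started at $I$, so that $\E\rho(B_s)=e^{-s\lambda_\rho}I$. Choose $t$ with $e^{-\lambda t}=\eta$. Since $\lambda\ge n/4$, for $d\le2q$ we have
$$\eta^{-d^2/\lambda}\le(n/q)^{8q^2/n}\le e^{3q}.$$
Put $W(x)=\langle u,\Ad_xu\rangle$. By \eqref{casimir},
$$\sum_d\eta^d|(u^{\otimes q})_d|^2\le e^{3q}\,\E\langle u^{\otimes q},\pi(B_t)u^{\otimes q}\rangle=e^{3q}\,\E W(B_t)^q.$$
It remains to show that $\|W(B_t)\|_q\le C\eta^2$.

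Let $\Phi$ be a smooth vector-valued function with $\Phi(I)\ne0$ and $\Delta\Phi=-\omega\Phi$. Put $\Gamma=\sum|e_\nu\Phi|^2$. Then
$$\Delta|\Phi|^q\le-q\omega|\Phi|^q+q(q-1)|\Phi|^{q-2}\Gamma.$$
By H\"older's inequality, $h(s)=\|\Phi(B_s)\|_q^2$ therefore satisfies
\begin{equation}\label{ode}
h'(s)\le-2\omega h(s)+2q\,\|\Gamma(B_s)\|_{q/2}.
\end{equation}

First take $\Phi(x)=uxu$. Here $\omega=\lambda$ and $h(0)\le1$. Also $\Gamma=\sum|ue_\nu xu|^2\le2$, as one sees by extending $(e_\nu)$ to a real orthonormal basis of all complex matrices. Thus
$$\|uB_su\|_q^2\le e^{-2\lambda s}+2q/\lambda.$$
Next take $\Phi=W$. Here $\omega=\lambda'$, $h(0)=1$, and $\Gamma=|[u,xux^{-1}]|^2\le4|uxu|^2$. Integrating \eqref{ode} gives
$$\|W(B_t)\|_q^2\le e^{-2\lambda't}+\frac{4q}{\lambda'-\lambda}\,\eta^2+\frac{8q^2}{\lambda\lambda'}.$$
The first term is at most $\eta^4e^{2t}\le\eta^4n^{1/\lambda}\le C\eta^4$. The other two are at most $C\eta^4$ because $q/n\le\eta^2$.
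\end{proof}

\begin{lemma}\label{key}
Let $q$ be even and $\sqrt{q/n}\le\eta\le1$. Let $S,S'$ have conjugation-invariant laws, with $|\widehat S(\rho)|$ and $|\widehat{S'}(\rho)|$ at most $\eta^{\min(\deg\rho,2q)}$ for all $\rho$. Then \eqref{hyp} holds with $\gamma=C_2\eta^2$, where $C_2$ is absolute.
\end{lemma}

\begin{proof}
Put $\bu(x)=u(x)^{\otimes q}$ and $\bv(x)=v(x)^{\otimes q}$. Let $T\phi(x)=\E\phi(xS)$ and $T'\phi(x)=\E\phi(xS')$, acting coordinatewise. By independence,
$$\E\langle u(XS),\Ad_Xv(XS')\rangle^q=\sum_{d=0}^{2q}\int\big\langle T\bu_d(x),\pi(x)T'\bv_d(x)\big\rangle\,d\mu(x).$$

Fix $d$, and write $\bu_d=\sum_{a=0}^d\bu_{d,a}$. The coordinates of $\bu_{d,a}$ lie in $\H_a$ for $a<d$, and in $\bigoplus_{b\ge d}\H_b$ for $a=d$. Then $\|T\bu_{d,a}\|_2\le\eta^a\|\bu_d\|_2$.

The matrix coefficients of $\pi$ on $\mathcal E_d$ are orthogonal to all polynomials of degree less than $d$. So in the term containing $\bu_{d,a}$, the components of $\bv_d$ in $\H_b$ with $b<d-a$ contribute nothing. On the remaining components, $T'$ has norm at most $\eta^{d-a}$. Hence the $d$th integral has modulus at most $(d+1)\eta^d\|\bu_d\|_2\|\bv_d\|_2$.

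By the Cauchy--Schwarz inequality and Lemma \ref{profile}, applied at each point, the whole sum is at most
$$(2q+1)(C\eta^2)^q\,\|u\|_{2q}^q\|v\|_{2q}^q.$$
Taking $q$th roots finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
Given $m$, let $q$ be the least even integer with $q\ge kmL$, so that $q\le2kmL$. Put $\eta_0=\epsilon+C_0\sqrt{2q/n}$. Then
$$|\widehat{S_{ij}}(\rho)|\le\eta_0^{\min(\deg\rho,2q)}\qquad(i\ne j).$$
For parallel indices this is Lemma \ref{char}. For the others it holds because $S_{ij}$ is Haar-distributed. The coefficients $\widehat S(\rho)$ multiply under independent products.

Suppose that $\eta_0\le\eta_1\le1$ and $\sqrt{q/n}\le\eta_1^m$. Then Lemma \ref{key} gives \eqref{hyp} with $\gamma=C_2\eta_1^{2m}$. By Theorem \ref{abs}, inequality \eqref{holder} holds as soon as
\begin{equation}\label{final}
r>(k-1)\,\eta_1\,(e^2C_2)^{1/(2m)}.
\end{equation}

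For (a), take $m=1$ and $\eta_1=\eta_0$. If $C$ is large, the assumption on $r$ gives both $\eta_0<1$ and \eqref{final}.

For (b), fix $\eta_1$ with $\epsilon<\eta_1<r/(k-1)$, and then fix $m$ so large that \eqref{final} holds. The conditions $\eta_0\le\eta_1$ and $\sqrt{q/n}\le\eta_1^m$ hold once $L/n$ is small in terms of $k,\epsilon,r$.
\end{proof}

\section{The Unitary Group}

\begin{thm}\label{unit}
Theorem \ref{orth} holds with $SU(n)$ in place of $SO(n)$.
\end{thm}

\begin{proof}
Define $\H_d$ using polynomials in the entries and their complex conjugates. The group entered the preceding section only through \eqref{conc}, \eqref{minors}, the bound on the scalars \eqref{scalars}, and \eqref{casimir} with $\lambda\ge(n-1)/2$. The first is available for $SU(n)$, and we check the other three.

The fundamental representations of $SU(n)$ are $\bigwedge^j\C^n$ and $\bigwedge^j\overline{\C^n}$ with $j\le n/2$. Their highest weight vectors are decomposable, which gives \eqref{minors}.

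The traceless matrices form an irreducible representation. On it, $A\mapsto\E SAS^{-1}$ acts by the scalar $(|\tr s|^2-1)/(n^2-1)\le\epsilon^2$.

Finally,
$$\sum e_\nu^2=-\Big(n-\frac1n\Big)I,\qquad\sum e_\nu\otimes e_\nu=\frac1nI-\Sigma,\qquad\sum e_\nu\otimes\bar e_\nu=K-\frac1nI.$$
The last two operators are bounded below by $-I$. A representation of degree $d$ occurs in a tensor product of $d$ factors $\C^n$ or $\overline{\C^n}$. This gives \eqref{casimir}, with $\lambda=n-1/n$ and $\lambda'=2n$.
\end{proof}

\section{Words and Progressions}

From now on $G$ is $SO(n)$ or $SU(n)$. For measurable sets $A_1,\dots,A_k$ of positive measure, write $\alpha=\prod\mu(A_i)$ and $L=\log(n/\alpha)$.

\begin{cor}\label{sets}
Consider a network as in Theorem \ref{orth} or \ref{unit}. For all measurable $f_i:G\to[-1,1]$,
$$\Big|\E\prod f_i(X_i)-\prod\int f_i\,d\mu\Big|\le C_k\big(\epsilon+n^{-1/2}\big).$$
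If $\epsilon+\sqrt{L/n}\le c_k$, then
$$\Big|\log\frac{\P(X_i\in A_i\text{ for all }i)}{\alpha}\Big|\le C_kL\big(\epsilon+\sqrt{L/n}\big).$$
\end{cor}

\begin{proof}
The first bound follows from case (a) and \eqref{additive}; it is trivial if the required $r$ exceeds $\frac12$.

For the second, call the probability $P$. Apply case (a) to $f_i=\max(\mathbf 1_{A_i},e^{-2L})$, with $r=C_k(\epsilon+\sqrt{L/n})\le\frac12$. Since $e^{-2L}=\alpha^2/n^2$,
$$P\le\E\prod f_i(X_i)\le P+\alpha^2/n^2.$$
Also $\int f_i^{1-r}d\mu\ge\mu(A_i)$ and $\int f_i^{1+r}d\mu\le(1+n^{-2})\mu(A_i)$. So \eqref{holder} gives
$$(1-n^{-2})\,\alpha^{1+2r}\le P\le(1+n^{-2})^k\alpha^{1-r},$$
and the claim follows.
\end{proof}

For the triple $(X,Y,XY)$ we may take $\epsilon=0$, and the resulting error $L^{3/2}/\sqrt n$ has the right order. In $SO(n)$, the entries $a=X_{11}$, $b=Y_{11}$ and $z=(XY)_{11}$ are distributed as the inner products of three independent uniform unit vectors. Their joint density is proportional to $(1-a^2-b^2-z^2+2abz)^{(n-4)/2}$. Let $\sqrt{(\log n)/n}\le t\le c$. For $|a|,|b|,|z|\le2t$, the ratio of this density to the product of its marginals is $\exp(nabz+O(nt^4))$. The sets $\{t\le\pm x_{11}\le2t\}$ therefore give $L\asymp nt^2$ and an error of order $nt^3$, of either sign.

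\begin{thm}\label{words}
Let $w_1,\dots,w_k$ be distinct elements of the free group on $\ell$ letters. Let $X,Y_1,\dots,Y_\ell$ be independent and Haar-distributed in $G$, and write $Y=(Y_1,\dots,Y_\ell)$. The constants below depend only on the words.
\begin{enumerate}
\item[(a)] If $L\le cn$, then
$$\Big|\log\frac{\P(Xw_i(Y)\in A_i\text{ for all }i)}{\alpha}\Big|\le\frac{CL^{3/2}}{\sqrt n}.$$
\item[(b)] For measurable $f_i:G\to[-1,1]$, put $\Lambda(Y)=\E[\prod f_i(Xw_i(Y))\,|\,Y]$ and $\Lambda_0=\prod\int f_i\,d\mu$. Then
$$|\E\Lambda(Y)-\Lambda_0|\le\frac C{\sqrt n},\qquad\E\big(\Lambda(Y)-\Lambda_0\big)^2\le\frac C{\sqrt n}.$$
\end{enumerate}
\end{thm}

Taking $w_i=y^{i-1}$ in (a) gives \eqref{AP}. Part (b) says that most individual common differences $Y$ already give the expected count.

\begin{proof}
Conjugating all the $Y_j$ by one independent Haar matrix preserves their joint law. Hence $(Xw_i(Y))_i$ has the same law as $(Uw_i(Y)V)_i$, where $U,V$ are Haar-distributed and $U,V,Y$ are independent. Conditionally on $Y$, this is a network with $D_i=w_i(Y)$.

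For a nontrivial word $w$ we have $\E\tr w(Y)=O_w(1)$. Indeed, on $O(n)$ and $U(n)$, the quantity $\frac1n\E\tr w(Y)$ tends to zero by asymptotic freeness. By the Weingarten formula it is a rational function of $n$ for large $n$; see \cite{Voi,CS} for both facts. Moments of degree less than $n$ are unchanged on passing to $SO(n)$ and $SU(n)$.

The function $\tr w(Y)$ is $O_w(\sqrt n)$-Lipschitz. By \eqref{conc}, outside an event of probability at most $e^{-n}$,
$$|\tr(D_i^{-1}D_j)|\le C\sqrt n\qquad\text{for all }i\ne j.$$
Off this event, Corollary \ref{sets} applies with $\epsilon=C/\sqrt n$. Now average over $Y$. The exceptional event is negligible in (a), because $\alpha\ge e^{-cn}$ with $c$ small. This proves (a) and the first bound in (b).

For the second bound, write $\Lambda(Y)^2$ using two independent copies of $X$. The same conjugation turns $\E\Lambda(Y)^2$ into an average over the network with the $2k$ members
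$$U_1w_i(Y)U_3^{-1},\qquad U_2w_i(Y)U_3^{-1}\qquad(1\le i\le k).$$
Its distinct parallel members involve distinct words. So Corollary \ref{sets} gives $\E\Lambda(Y)^2=\Lambda_0^2+O(n^{-1/2})$. Together with the first bound, this proves the second.
\end{proof}

The restriction $L\le cn$ cannot be removed. Let
$$A_1=A_2=\{\Re x_{11}\ge\cos\tfrac\pi6\},\qquad A_3=\{\Re x_{11}<0\}.$$
These sets have measure at least $e^{-Cn}$. If $X\in A_1$ and $XY\in A_2$, then $XY^2=(XY)X^{-1}(XY)$ moves the first basis vector through an angle of at most $\pi/2$. Hence $XY^2\notin A_3$. We do not claim that the error term in \eqref{AP} is optimal for progressions.

\begin{thebibliography}{99}

\bibitem{AGL} N. Avni, I. Glazer and M. Larsen. Fourier and small ball estimates for word maps on unitary groups. Preprint, 2024.

\bibitem{BHR} A. Bhangale, P. Harsha and S. Roy. Mixing of 3-term progressions in quasirandom groups. In \emph{Proc. ITCS}, 2022.

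\bibitem{Bla} N. M. Blachman. The convolution inequality for entropy powers. \emph{IEEE Trans. Inform. Theory} 11 (1965).

\bibitem{Bor} C. Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.} 180 (1982).

\bibitem{CM} S. Chatterjee and E. Meckes. Multivariate normal approximation using exchangeable pairs. \emph{ALEA} 4 (2008).

\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280 (2015).

\bibitem{CS} B. Collins and P. \'Sniady. Integration with respect to the Haar measure on unitary, orthogonal and symplectic group. \emph{Comm. Math. Phys.} 264 (2006).

\bibitem{DDN} A. D'Aristotile, P. Diaconis and C. M. Newman. Brownian motion and the classical groups. In \emph{IMS Lecture Notes Monogr. Ser.} 41, 2003.

\bibitem{EKLM} D. Ellis, G. Kindler, N. Lifshitz and D. Minzer. Product mixing in compact Lie groups. arXiv:2401.15456.

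\bibitem{Gow} W. T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.} 17 (2008).

\bibitem{JM} T. Jiang and Y. Ma. Distances between random orthogonal matrices and independent normals. \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{KR} B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. In \emph{Proc. STOC}, 2011.

\bibitem{M1} E. Meckes. Linear functions on the classical matrix groups. \emph{Trans. Amer. Math. Soc.} 360 (2008).

\bibitem{M2} E. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.

\bibitem{Nel} E. Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12 (1973).

\bibitem{Pel} S. Peluse. Mixing for three-term progressions in finite simple groups. \emph{Math. Proc. Cambridge Philos. Soc.} 165 (2018).

\bibitem{Tao} T. Tao. Mixing for progressions in nonabelian groups. \emph{Forum Math. Sigma} 1 (2013).

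\bibitem{Voi} D. Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.} 104 (1991).

\end{thebibliography}

\end{document}
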